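\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm,a4paper]{geometry}
\usepackage[noend]{algorithmic}
\usepackage[ruled]{algorithm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wtot}{w_{\mathrm{tot}}}
\newcommand{\ptot}{p_{\mathrm{tot}}}

\begin{document}

\title{Tight Bounds for Online Weighted Flow Time\\ on a Single Machine}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the online version of $1|r_j,pmtn|\sum w_j(C_j-r_j)$: jobs arrive over time, and a single preemptive machine must minimize their total weighted flow time. Let $W$, $P$ and $D$ be the ratios between the largest and the smallest weight, processing time and density. Azar \& Touitou gave an algorithm with competitive ratio $O(\min\{\log W,\log P,\log D\})$, while the lower bound of Bansal \& Chan is below both $\sqrt{\log W}$ and $\sqrt{\log\log P}$. We show that the optimal deterministic ratio is
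\[
\Theta(\min\{\log W,\ \log\log P,\ \log\log D\}).
\]
The upper bound is an exponential improvement in $P$ and $D$. It comes from a combinatorial algorithm that knows none of the parameters, and it holds simultaneously for all objectives $\sum w_j(f(C_j)-f(r_j))$ with $f$ nondecreasing. We also prove that no randomized online algorithm has a constant competitive ratio.
\end{abstract}

\section{Introduction}

A set of $n$ jobs has to be processed on one machine, with preemption allowed. Job $j$ has a release date $r_j$, a processing time $p_j>0$ and a weight $w_j>0$; its density is $w_j/p_j$. An online algorithm learns of $j$, together with $p_j$ and $w_j$, at time $r_j$. If $C_j$ denotes the completion time of $j$, then the cost of a schedule is
\begin{equation}\label{eq:cost}
\sum_j w_j\bigl(f(C_j)-f(r_j)\bigr),
\end{equation}
where $f$ is nondecreasing and left-continuous. The central case is $f(t)=t$, the \emph{total weighted flow time}. An algorithm is $c$-competitive if, on every instance, its (expected) cost is at most $c$ times that of an optimal offline schedule. We write $W$, $P$ and $D$ for the largest ratio between two weights, two processing times and two densities, respectively.

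Our starting point is the work of Cheung, Mestre, Shmoys, \& Verschae~\cite{CMSV} on min-sum scheduling with arbitrary cost functions $f_j$. Their primal-dual algorithm has ratio $4+\epsilon$ without release dates. With release dates its guarantee grows linearly in the number of distinct dates, and they ask whether a constant is possible. They also single out the costs $f_j=w_jf$, for which one sequence is within a factor of 4 for all $f$ at once if there are no release dates~\cite{Epstein}. Weighted flow time is the best-known special case with release dates, and offline it now has an approximation scheme~\cite{ARW23}. Online, the problem has stayed wide open. In terms of $P$, the known upper and lower bounds are more than an exponential apart, and it was not known whether randomization gives a constant ratio.

We determine the deterministic ratio and answer the question on randomization. Let
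\[
\Phi=\min\{\log W,\ \log\log P,\ \log\log D\}.
\]
Logarithms are binary, and in asymptotic statements each of them is taken to be at least~1.
\begin{itemize}
\item There is a deterministic $O(\min\{\Phi,\log n\})$-competitive algorithm for \eqref{eq:cost}. It does not need to know $W$, $P$, $D$, $n$ or $f$ (Theorem~\ref{thm:upper}).
\item For weighted flow time, every deterministic algorithm has ratio $\Omega(\Phi)$. If $f$ is not revealed to the algorithm, then the whole bound $\min\{\Phi,\log n\}$ is tight (Theorem~\ref{thm:det}).
\item For weighted flow time, every randomized algorithm has ratio $\Omega(\log\Phi)$, even against an oblivious adversary (Theorem~\ref{thm:rand}).
\end{itemize}
We do not know whether the last bound is tight.

\paragraph{Our Techniques}
For a schedule $\sigma$, let $U_\sigma(t)$ be the total weight of the jobs with $r_j\le t<C_j$. The cost \eqref{eq:cost} equals $\int U_\sigma(t)\,df(t)$, so it suffices to compare unfinished weight at every single time.

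Our algorithm combines two known ideas. The first, due to Bansal \& Dhamdhere~\cite{BD07}, is to keep one queue per weight class, ordered by remaining processing time, and to balance the weights of the queues. This loses a constant for every class. The second is to order all jobs by density, which is optimal if a partly processed job counts only for its unprocessed fraction (see~\cite{BLMP}). This loses the weight of the partly processed jobs, and these can be limited to about $L=\log P$ per class. Hence the density order is harmless for jobs that are $L$ times lighter than the current optimum, and only $\log L$ classes need a queue of their own.

The difficulty is that the optimum moves up and down, so the same job is light at one time and heavy at another. We handle this by placing the jobs along an axis that measures weight, and always processing the topmost one. Each class has a private \emph{shelf} with $L$ places. All other jobs share a \emph{pool}, in which a job of weight $w$ must stay above height $Lw$. A job is then treated as light exactly at the heights at which it is light. The pool resembles the way in which Megow \& Verschae~\cite{MV} schedule light jobs in weight space for an offline problem. The analysis follows the work lying below a moving bar, as in Azar \& Touitou~\cite{AT18}.

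For the lower bounds we show that scheduling contains a version of Meyerson's parking permit problem~\cite{Meyerson}. The days of that problem become portions of the backlog, with rapidly decreasing sizes. A permit is a job released \emph{after} the days that it covers. The algorithm buys the permit by leaving this job unfinished while it clears older work. The adversary then removes some of the latest days simply by letting time pass. The deterministic bound follows from an adaptation of Meyerson's counting argument. The randomized bound uses a memoryless stopping rule, as his does. It needs an additional concentration argument, because our algorithm sees the days before it decides on the permit.

\paragraph{Previous Results}
Chekuri, Khanna, \& Zhu~\cite{CKZ} gave an $O(\log^2P)$-competitive algorithm that knows $P$, and constant lower bounds for deterministic and randomized algorithms. Bansal \& Dhamdhere~\cite{BD07} obtained ratio $O(\log W)$, as well as $O(\log nP)$ with advance knowledge of the parameters. The best upper bound that we know of is the $O(\min\{\log W,\log P,\log D\})$ of Azar \& Touitou~\cite{AT18}. Bansal \& Chan~\cite{BC09} proved the deterministic lower bound
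\[
\Omega\Bigl(\min\Bigl\{\sqrt{\log W/\log\log W},\ \sqrt{\log\log P/\log\log\log P}\Bigr\}\Bigr).
\]
Their adversary is adaptive, and we know of no earlier superconstant bound for randomized algorithms. A constant ratio is possible if the online machine is faster by a factor $1+\epsilon$~\cite{BLMP}.

Offline, Bansal \& Pruhs~\cite{BP14} gave an $O(\log\log P)$-approximation for arbitrary costs $f_j$, using knapsack-cover inequalities and geometric set cover. For weighted flow time this was improved to a constant by Batra, Garg, \& Kumar~\cite{BGK} and Feige, Kulkarni, \& Li~\cite{FKL}, and later to $1+\epsilon$ by Armbruster, Rohwedder, \& Wiese~\cite{ARW23}. For arbitrary costs and quasi-polynomially bounded processing times, the last authors obtain ratio $2+\epsilon$ in quasi-polynomial time~\cite{ARW25}.

\paragraph{Organization of the paper}
Section~\ref{sec:alg} presents the algorithm and its analysis. Section~\ref{sec:lower} develops the reduction behind both lower bounds and shows that the algorithm is optimal up to a constant factor. Section~\ref{sec:rand} treats randomized algorithms.

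\section{An $O(\log\log P)$-competitive algorithm}\label{sec:alg}

Let $\hat w_j$ be $w_j$ rounded up to a power of two. \emph{Class $w$} consists of the jobs with $\hat w_j=w$. There are at most $\log W+2$ classes. We write $q_j$ for the current remaining processing time of job $j$.

The algorithm maintains a parameter $L$. If $R$ is the largest ratio between the processing times of two jobs of the same class released so far, then $L$ is the least power of two with $L\ge\log R+3$. Thus $L$ never decreases. Since $R\le\min\{P,2D\}$, we always have
\begin{equation}\label{eq:L}
L\le 2\log\min\{P,2D\}+6 .
\end{equation}

Every released and unfinished job is either on the \emph{shelf} of its class or in the \emph{pool}. The shelf of class $w$ holds at most $L$ jobs, sorted by nonincreasing $q_j$. Its $i$th job has \emph{height} $iw$. A new job joins its shelf. If the shelf then holds $L+1$ jobs, the last one moves to the pool, where it stays until it is completed.

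When job $j$ enters the pool it receives a \emph{floor} $a_j$ and a \emph{rate} $\rho_j$,
\[
a_j=L\hat w_j,\qquad \rho_j=2^{\lceil\log q_j\rceil}/\hat w_j ,
\]
computed from the values of $L$ and $q_j$ at that moment and never changed. The \emph{length} of a pool job is $q_j/\rho_j$. It lies in $(\hat w_j/2,\hat w_j]$ on entry and shrinks when the job is processed.

A \emph{layout} assigns to each pool job $j$ a finite union of intervals of $(a_j,\infty)$ whose measure is the length of $j$, such that different jobs get disjoint sets. An interval of measure $z$ assigned to $j$ represents $\rho_jz$ units of work. The \emph{greedy layout} is built by sweeping the axis upward. Each point goes to a job of largest rate among those whose floor is below the point and which are not yet completely placed. Ties favor the job that entered the pool last. If there is no such job, the point stays empty.

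Let $H$ be the largest height that is occupied, either by a shelf job or in the greedy layout, with $H=0$ if no job is present. The algorithm always processes a job at height $H$; see Algorithm~\ref{alg}.

\begin{algorithm}[t]
\caption{\textsc{shelves-and-pool}}\label{alg}
\begin{algorithmic}[1]
\STATE \COMMENT{When job $j$ is released; simultaneous releases are handled one by one}
\STATE Update $L$, and insert $j$ into the shelf of class $\hat w_j$
\IF{this shelf holds $L+1$ jobs}
\STATE Move its last job to the pool, and fix the floor and the rate of that job
\STATE Recompute the greedy layout
\ENDIF
\STATE \COMMENT{At all other times}
\IF{some shelf job has height $H$}
\STATE Process it \COMMENT{break ties by choosing the heaviest class}
\ELSIF{the pool is not empty}
\STATE Process the job that owns the topmost interval of the greedy layout
\ENDIF
\end{algorithmic}
\end{algorithm}

Processing changes the arrangement only at the top. A shelf job that is processed is the last on its shelf, and it remains the last. Processing the topmost pool job shortens the topmost interval, and what remains is the greedy layout for the new lengths. In particular $H$ does not increase between releases. The greedy layout has $O(n)$ intervals, so the algorithm switches jobs $O(n)$ times between two releases and runs in polynomial time.

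\subsection{Analysis}

We prove two inequalities. The height $H$ is at most twice the unfinished weight of any schedule, and the unfinished weight of the algorithm is at most $O(\min\{\Phi,\log n\})$ times $H$. We begin with a standard property of the greedy layout.

\begin{lemma}\label{lem:greedy}
For every $x\ge0$, the greedy layout places at least as much work in $(0,x]$ as any other layout.
\end{lemma}

\begin{proof}
Given a layout and $\rho>0$, let $z(\rho)$ be the measure of the part of $(0,x]$ assigned to jobs of rate at least $\rho$. The work in $(0,x]$ is $\int_0^\infty z(\rho)\,d\rho$, so it suffices to show that the greedy layout maximizes each $z(\rho)$.

Fix $\rho$ and consider only jobs of rate at least $\rho$. Let $y\in[0,x]$ be smallest such that the greedy layout fills $(y,x]$ with these jobs. They have priority over all others, so each of them with floor below $y$ is placed entirely below $y$. Hence the greedy value of $z(\rho)$ is $x-y$ plus the total length of those with floor below $y$. No layout does better, because the remaining ones cannot be placed below $y$.
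\end{proof}

Let $V=\sum_jq_j$ be the current backlog of the algorithm. For $x\ge0$, let $B(x)$ be the remaining work of the shelf jobs of height at most $x$, plus the work that the greedy layout places in $(0,x]$. Then $B$ is nondecreasing, $B(x)\le V$, and $B(x)=V$ if and only if $x\ge H$.

\begin{lemma}\label{lem:release}
Let $B$ and $B'$ be the functions just before and just after the release of a job of class $w$ with processing time $p$. Then for all $x\ge0$,
\[
B'(x)\ge B(x)\qquad\text{and}\qquad B'(x+w)\ge B(x)+p .
\]
\end{lemma}

\begin{proof}
Updating $L$ changes no height and no floor, and below $L$ denotes the updated value. The work at each place of each shelf does not decrease. If a job enters the pool, we can extend the old layout by placing this job above everything else. By Lemma~\ref{lem:greedy}, the pool's work below $x$ does not decrease either. This proves the first inequality, and it shows that for the second we may ignore any shelf, or the pool, as we please.

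Let $i=\lfloor x/w\rfloor$. Suppose first that $i<L$ or that no job moves to the pool. Then the first $i+1$ places of the new shelf hold the $i+1$ largest among the old shelf jobs and the new job (or all of them, if there are fewer). Their work is at least that of the first $i$ old jobs plus $p$, and the claim follows.

Otherwise $x\ge Lw$, and a job with some remaining time $q$ moves to the pool. The whole shelf lies at height at most $x$, both before and after, and its work changes by $p-q$. The moved job has floor $Lw\le x$ and length at most $w$. So there is a layout that agrees with the old one on $(0,x]$, places the moved job inside $(x,x+w]$, and places everything else higher up. By Lemma~\ref{lem:greedy}, the pool contributes at least $q$ more to $B'(x+w)$ than to $B(x)$.
\end{proof}

\begin{lemma}\label{lem:height}
For every schedule $\sigma$ and every time $t^*$, the height at time $t^*$ satisfies $H\le 2U_\sigma(t^*)$.
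\end{lemma}

\begin{proof}
Let $S$ be the set of jobs that are released but unfinished in $\sigma$ at time $t^*$. We follow three quantities up to time $t^*$:
\begin{itemize}
\item $x$, the sum of $\hat w_j$ over the jobs of $S$ released so far;
\item $G=V-B(x)$, the work of the algorithm above height $x$;
\item $G^*$, the work that remains in $\sigma$ on released jobs outside $S$.
\end{itemize}
We claim that $G\le G^*$ throughout. Initially both are zero.

If a job $j\in S$ is released, then $V$ grows by $p_j$ and $x$ grows by $\hat w_j$. By the second inequality of Lemma~\ref{lem:release}, $G$ does not increase. If a job $j\notin S$ is released, then $G^*$ grows by $p_j$, and by the first inequality $G$ grows by at most $p_j$.

Between releases, $G^*$ is nonnegative and decreases at rate at most 1. As long as $G>0$ we have $H>x$, so the algorithm works above height $x$. Then $B(x)$ stays constant and $G$ decreases at rate 1. Once $G=0$, it stays zero until the next release. This proves the claim.

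At time $t^*$ we have $G^*=0$. Hence $G=0$, and $H\le x\le2U_\sigma(t^*)$.
\end{proof}

It remains to bound the weight that lies below height $H$. Call a pool job \emph{started} if it has been processed since it entered the pool. These are the only pool jobs whose length may be much smaller than their weight.

\begin{lemma}\label{lem:started}
For all $w$ and $\ell$, at any time the pool contains at most $\ell$ started jobs of class $w$ that entered while $L=\ell$.
\end{lemma}

\begin{proof}
Let $J$ be the set of jobs of class $w$ now in the pool that entered while $L=\ell$. They all have floor $\ell w$. If two of them have the same rate, then the greedy layout places the later one entirely below the earlier one. The later one has therefore never been processed in the pool. So the started jobs of $J$ have distinct rates, and it suffices to show that $J$ has at most $\ell$ different rates.

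Let $t$ be the moment at which the last job of $J$ entered. Let $p^-$ and $p^+$ be the smallest and largest processing times among the jobs of class $w$ released up to that moment. By the definition of $L$ we have $\log(p^+/p^-)+3\le\ell$. Call a job \emph{short} if its remaining time is less than $p^-$. The jobs of $J$ that were not short on entry have at most $\log(p^+/p^-)+2$ different rates. We finish by showing that at most one job of $J$ was short on entry.

Up to moment $t$, the shelf of class $w$ never holds two short jobs. Indeed, a job becomes short only by being processed, and on a shelf only a job of least remaining time is processed. Suppose that $j\in J$ was short on entry. Then it left behind a shelf without short jobs. From then until $t$ we have $L=\ell$, so the shelf reaches height at most $\ell w$, while $j$ lies above $\ell w$. No job on this shelf is processed during that period. Hence no job of $J$ that entered after $j$ was short on entry.
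\end{proof}

\begin{lemma}\label{lem:weight}
At any time, the unfinished weight of the algorithm is at most $(3k+2)H$, where $k=3+\log\min\{W,L,n\}$.
\end{lemma}

\begin{proof}
We bound the rounded weights. Let $L'=\min\{L,n\}$, and recall that there are at most $\log W+2$ classes.

The shelf of class $w$ has weight at most $\min\{H,L'w\}$, and it is empty if $w>H$. There are at most $\log L'+1$ classes with $H/L'<w\le H$, and the shelves with $w\le H/L'$ weigh at most $2H$ together. So all shelves together weigh at most $kH$.

A pool job that is not started has length greater than $\hat w_j/2$. The layout fits into $(0,H]$, so these jobs weigh at most $2H$.

Group the started jobs by their class $w$ and by the value $\ell$ of $L$ at their entry. By Lemma~\ref{lem:started}, group $(w,\ell)$ weighs at most $\ell w$. If it is not empty, then its floor satisfies $\ell w<H$. Moreover $\ell\le L'$, because the shelf held $\ell+1$ jobs at the time of entry. Both $\ell$ and $w$ are powers of two. Hence the groups with a given $w$ weigh at most $2H$, and so do the groups with a given $\ell$. As there are at most $\log L'+1$ values of $\ell$, the started jobs weigh at most $2kH$.
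\end{proof}

\begin{theorem}\label{thm:upper}
At every time, the unfinished weight of \textsc{shelves-and-pool} is within a factor $O(\min\{\Phi,\log n\})$ of the unfinished weight of any schedule. In particular, the algorithm is $O(\min\{\Phi,\log n\})$-competitive for weighted flow time, and for the cost \eqref{eq:cost} with any $f$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:height} and~\ref{lem:weight}, the factor is at most $22+6\log\min\{W,L,n\}$. By \eqref{eq:L}, this is $O(\min\{\Phi,\log n\})$. Integrating with respect to $df$ gives the second statement.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

We first describe a covering game. We then show that every online scheduling algorithm yields a strategy for this game, and finally that no strategy is good.

\subsection{A covering game}

The game has integer parameters $K\ge1$ and $b\ge m\ge2$. It is played on the complete $b$-ary tree of height $K$. Leaves have level 0, and a node of level $k$ has weight $m^k$. The $N=b^K$ leaves are called \emph{days} and are numbered $1,\dots,N$ from left to right. At each stage some days are \emph{open}, and each open day carries a \emph{charge}. The nodes are visited in postorder.
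\begin{itemize}
\item When a day is visited, it is opened with charge 1.
\item A visit to an internal node $u$ of level $k$ is called an \emph{offer}. Let $\mathcal D_u$ be the set of open days below $u$. First the player chooses $\lambda\in\mathcal D_u\cup\{\infty\}$. If $\lambda\ne\infty$, then the charge of $\lambda$ is set to $m^k$, and the charges of all later days of $\mathcal D_u$ are set to 0. Next the adversary chooses $\tau\in\mathcal D_u$, and all days of $\mathcal D_u$ after $\tau$ are closed for good.
\end{itemize}
The first day below $u$ is still open after the offer at $u$. At the end, the player pays the total charge $\Gamma$ of the open days. A \emph{cover} is a set of nodes such that every day that is open at the end belongs to it or lies below one of its members. Let $\Gamma^*\ge1$ be the least weight of a cover.

\subsection{From the game to scheduling}

Fix a deterministic online algorithm $\mathcal A$. Let $M=32\cdot8^KN$, and give day $d$ the size $s_d=M^{N-d}$. Note that $\sum_{e>d}s_e\le2s_d/M$. Every node $u$ becomes a job, also called $u$. Its weight is the weight of the node, and its processing time $p_u$ is the total size of all leaves of its subtree.

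We build an instance while the game is played, using a clock that starts at 0. Job $u$ is released at the current clock time when node $u$ is visited. A visit to a day does not advance the clock. Consider an offer at a node $u$ of level $k$, at clock time $t$. For $d\in\mathcal D_u$ put
\[
t_d=t+p_u+\sum_{e\in\mathcal D_u,\ e>d}s_e .
\]
Thus later days have earlier times $t_d$. We run $\mathcal A$ on the jobs released so far, as if no further job were coming, and define the move of the player as follows:
\begin{quote}
$\lambda$ is the first day $d\in\mathcal D_u$ such that job $u$ has remaining time at least $8^{-k}s_d$ at time $t_d$, and $\lambda=\infty$ if there is no such day.
\end{quote}
When the adversary has chosen $\tau$, we advance the clock to $t_\tau$. No job is released strictly between $t$ and $t_\tau$, so the actual run of $\mathcal A$ agrees with the hypothetical one up to time $t_\tau$.

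The move $\lambda$ depends only on earlier moves of the adversary, so we have defined a strategy for the player. The offer at $u$ advances the clock by at most $2p_u$. By induction, after every visit
\begin{equation}\label{eq:balance}
\text{(total work released)}-\text{(clock time)}=\sum_{d\text{ open}}s_d .
\end{equation}
Let $T$ be the final clock time.

\begin{lemma}\label{lem:witness}
At time $T$, algorithm $\mathcal A$ has a set of unfinished jobs of total weight $\Gamma$, each with remaining time at least $8^{-K}/2$.
\end{lemma}

\begin{proof}
Let $d$ be a day that ends open and with positive charge. Let $u$ be the node at whose visit this charge was set for the last time, and let $k$ be its level. Different days give different nodes, and the weight of $u$ equals the charge. It remains to bound the remaining time of $u$.

When the visit to $u$ ends, job $u$ has remaining time at least $8^{-k}s_d$. This is clear if $u=d$. Otherwise $d=\lambda\le\tau$ in the offer at $u$, so $t_\tau\le t_d$, and the claim follows from the definition of $\lambda$.

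Afterwards, time passes only during offers. Consider a later offer at a node $v$ that is not an ancestor of $u$. All days below $v$ come after $d$, so this offer lasts at most $2p_v\le4s_d/M$. There are fewer than $N$ offers, so offers of this kind last at most $8^{-K}s_d/8$ in total.

Now consider the offer at the ancestor $v$ of $u$ of level $i>k$. Day $d$ stays open and keeps its charge, so in this offer $d\le\tau$ and $d<\lambda$. The first inequality says that the offer ends by time $t_d$. The second says that, in the hypothetical run, job $v$ has received more than $p_v-8^{-i}s_d$ units of processing by time $t_d$. So during this offer all other jobs together receive at most
\[
8^{-i}s_d+\sum_{e>d}s_e\le2\cdot8^{-i}s_d .
\]
Summing over $i>k$ gives at most $\frac27\,8^{-k}s_d$. Since $\frac18+\frac27<\frac12$, job $u$ has remaining time at least $8^{-k}s_d/2\ge8^{-K}/2$ at time $T$.
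\end{proof}

\begin{lemma}\label{lem:offline}
For every cover $S$ there is a schedule that completes all jobs outside $S$ by time $T$.
\end{lemma}

\begin{proof}
A set of jobs can be completed by time $T$ if, for every release date $r$, its members released at time $r$ or later have total processing time at most $T-r$. (Process them in order of release, and look at the last busy period.)

Fix $r$, consider the first visit that takes place at clock time $r$, and let $\Pi$ be the total work released at this visit or later. Apply \eqref{eq:balance} just before this visit and at the end. It follows that $\Pi-(T-r)$ is at most the total size of the days that are opened at this visit or later and end open. Each such day lies in the subtree of a node of $S$, and that node is visited no earlier than the day. The processing time of a node is the total size of the days in its subtree. Hence the jobs of $S$ account for at least $\Pi-(T-r)$ of the work $\Pi$, and the others account for at most $T-r$.
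\end{proof}

With $f(t)=0$ for $t\le T$ and $f(t)=1$ for $t>T$, these two lemmas say that $\mathcal A$ pays at least $\Gamma$ and the optimum at most $\Gamma^*$. This instance has fewer than $2N$ jobs. To get the same conclusion for flow time, we use the usual device of appending a long stream of tiny jobs.

\begin{lemma}\label{lem:stream}
The instance can be extended by jobs released at time $T$ or later so that the weighted flow time of $\mathcal A$ is at least $\Lambda\Gamma$ and the optimal one is at most $3\Lambda\Gamma^*$. Here $\Lambda$ depends only on $K$, $m$ and $b$. The extended instance has $W=m^K$, and both $\log P$ and $\log D$ are $O(N\log N)$.
\end{lemma}

\begin{proof}
Let $\wtot$ and $\ptot$ be the total weight and processing time of the tree jobs. Then $T\le2\ptot$. Put $\eta=8^{-K}/(2\wtot)$, and let $\Lambda\ge3\wtot\ptot$ be a multiple of $\eta$. At each of the times $T,T+\eta,\dots,T+\Lambda-\eta$, release a job of weight 1 and processing time $\eta$.

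Consider a time in $[T,T+\Lambda)$. If $\mathcal A$ has completed none of the jobs of Lemma~\ref{lem:witness}, then its unfinished weight is at least $\Gamma$. Otherwise it has spent at least $8^{-K}/2=\wtot\eta$ units of time on tree jobs since time $T$. Then at least $\wtot\ge\Gamma$ of the new jobs are unfinished. So $\mathcal A$ pays at least $\Lambda\Gamma$.

Offline, we apply Lemma~\ref{lem:offline} to a cover of weight $\Gamma^*$, process each new job on release, and finish the cover at the end. The new jobs cost $\Lambda$. The tree jobs cost at most $\wtot(T+\ptot)+\Lambda\Gamma^*\le\Lambda(1+\Gamma^*)$. The total is at most $3\Lambda\Gamma^*$.

Finally, $M$, $\wtot$ and $1/\eta$ are polynomial in $N$. All processing times lie in $[\eta,M^N]$, and $D\le PW$.
\end{proof}

The proof allows $\Lambda$ to be arbitrarily large, so an additive constant in the definition of competitiveness would not help the algorithm.

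\subsection{Tight example}

\begin{lemma}\label{lem:detgame}
Let $m=2$ and $b=4$. Against every strategy of the player, the adversary can force $\Gamma\ge(K+1)\Gamma^*/4$.
\end{lemma}

\begin{proof}
The adversary chooses $\tau=\lambda$ if $\lambda\neq\infty$, and otherwise closes nothing. Then every open day has charge at least 1, and the charge of a day never decreases while it is open.

Call a node \emph{active} if its subtree contains a day that ends open. Let $A_k$ be the number of active nodes of level $k$. Let $n_k$ be the number of days that end open with charge at least $2^k$. We claim that
\begin{equation}\label{eq:count}
A_0=n_0,\qquad A_k\le A_{k-1}/4+n_k\quad(1\le k\le K).
\end{equation}
At most $A_{k-1}/4$ nodes of level $k$ have four active children. Let $u$ be any other active node of level $k\ge1$. Each child of $u$ had an open day when the offer at $u$ began. So some day below $u$ was closed by an offer at $u$ or at an ancestor of $u$. Consider the last such offer. It closed a day below $u$ and left another one open, so its day $\tau=\lambda$ lies below $u$. This day received a charge of at least $2^k$, and it is never closed. This proves \eqref{eq:count}.

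Let $\Sigma=\sum_{k=0}^K2^kA_k$. A day of charge $c$ contributes less than $2c$ to $\sum_k2^kn_k$. So \eqref{eq:count} gives $\Sigma\le\Sigma/2+2\Gamma$, that is, $\Sigma\le4\Gamma$. For each $k$ the active nodes of level $k$ form a cover, of weight $2^kA_k$. Hence $(K+1)\Gamma^*\le\Sigma\le4\Gamma$.
\end{proof}

\begin{theorem}\label{thm:det}
Every deterministic online algorithm for weighted flow time has competitive ratio $\Omega(\Phi)$, even if it is given upper bounds on $W$, $P$ and $D$ in advance. For the cost \eqref{eq:cost} with unknown $f$, every deterministic online algorithm has ratio $\Omega(\min\{\Phi,\log n\})$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:stream} and~\ref{lem:detgame}, for every $K$ there is an instance on which the ratio for weighted flow time is at least $(K+1)/12$. It has $W=2^K$, and $\log P$ and $\log D$ are $O(K4^K)$. Given bounds on $W$, $P$ and $D$, we can therefore take $K=\Omega(\Phi)$. For the second statement we omit the stream and use the step function $f$ described before Lemma~\ref{lem:stream}. This instance has fewer than $2\cdot4^K$ jobs.
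\end{proof}

\section{Randomized algorithms}\label{sec:rand}

We now give a random adversary that ignores the moves of the player. Let $K\ge3$, and put
\[
m=256K^5,\qquad b=mK,\qquad \theta=1-1/m .
\]
At each offer the adversary draws an independent random variable $G\in\{1,2,\dots\}$ with $\Pr[G>i]=\theta^i$. It keeps the open days below the first $g=\min\{G,b\}$ children and closes the others. We will use that, for integers $i\ge0$,
\begin{equation}\label{eq:geom}
\E[\min\{G,i\}]=m(1-\theta^i).
\end{equation}

The mean of $G$ is the ratio between consecutive weights. A player who knew only the expected charges of the children would therefore gain almost nothing from an offer. The actual player has seen these charges, but the next lemma shows that there are too many children for this to matter.

\begin{lemma}\label{lem:randalg}
For every deterministic strategy of the player, $\E[\Gamma]\ge m^K/2$.
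\end{lemma}

\begin{proof}
For a node $u$ of level $k$, let $\Gamma_u$ be the total charge in its subtree just after the visit to $u$. Put $X_u=\min\{\Gamma_u,(K+1)m^k\}$ and $\alpha_k=1-k/(2K)$. We prove by induction on $k$ that
\begin{equation}\label{eq:ind}
\E[X_u\mid\text{the play before the subtree of $u$ is entered}]\ \ge\ \alpha_km^k .
\end{equation}
For the root this gives the lemma. For $k=0$ it is clear.

Let $k\ge1$. We condition throughout on the play before the subtree of $u$. Let $u_1,\dots,u_b$ be the children of $u$, and let $Y_l$ be $X_{u_l}$ minus its conditional expectation given the play before the subtree of $u_l$. The $Y_l$ are martingale differences with $|Y_l|\le(K+1)m^{k-1}$. Let $Z=\max_i|Y_1+\dots+Y_i|$. By Doob's $L^2$ maximal inequality,
\[
\E[Z]\le2\sqrt b\,(K+1)m^{k-1}=\frac{K+1}{8K^2}\,m^k\le\frac{m^k}{4K}.
\]
Put $a=\alpha_{k-1}m^{k-1}$. By induction, $X_{u_1}+\dots+X_{u_i}\ge ia-Z$ for all $i\le b$.

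Now consider the offer at $u$. Let $i=b$ if $\lambda=\infty$, and otherwise let $\lambda$ lie in the subtree of $u_{i+1}$. The charges below the first $\min\{g,i\}$ children survive the offer. If $g>i$, then so does the charge $m^k$ on day $\lambda$. Hence
\[
\Gamma_u\ \ge\ a\min\{g,i\}+m^k\,\mathbf 1[g>i]-Z .
\]
The right-hand side is at most $ab+m^k\le(K+1)m^k$, so it is also a lower bound on $X_u$.

The variable $G$ is independent of $i$. If $i<b$, then by \eqref{eq:geom} the first two terms have conditional expectation
\[
\alpha_{k-1}m^k(1-\theta^i)+m^k\theta^i\ \ge\ \alpha_{k-1}m^k .
\]
If $i=b$, their conditional expectation is $\alpha_{k-1}m^k(1-\theta^b)$, and $\theta^b\le e^{-K}\le1/(4K)$. In both cases it is at least $(\alpha_{k-1}-1/(4K))m^k$. Subtracting $\E[Z]$ gives \eqref{eq:ind}.
\end{proof}

A cover, in contrast, is chosen with hindsight, and it gains a little at each level.

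\begin{lemma}\label{lem:randopt}
$\E[\Gamma^*]\le4m^K/\log K$.
\end{lemma}

\begin{proof}
For a node $u$ of level $k$, let $\Gamma^*_u$ be the least weight of a set of nodes in its subtree that covers the days of this subtree that are open just after the visit to $u$. The distribution of $\Gamma_u^*$ depends only on $k$. Define $c_k$ by $\E[\Gamma^*_u]=m^k/c_k$. Then $c_0=1$, and $c_k\ge1$ since $u$ alone covers its subtree.

For $k\ge1$ we have $\Gamma^*_u\le\min\{m^k,\sum_{l\le g}\Gamma^*_{u_l}\}$, and $G$ is independent of the $\Gamma^*_{u_l}$. Write $c=c_{k-1}$. Jensen's inequality, applied for each value of $G$, and \eqref{eq:geom} give
\[
\frac1{c_k}\ \le\ \E\Bigl[\min\Bigl\{1,\frac{G}{mc}\Bigr\}\Bigr]\ \le\ \frac{1-\theta^{\lceil mc\rceil}}{c}\ \le\ \frac{1-16^{-c}}{c}.
\]
The last step uses $\theta^m\ge1/4$ and $\lceil mc\rceil\le2mc$. Therefore $c_k\ge c+16^{-c}$, and so
\[
16^{c_k}\ \ge\ 16^c\,(1+16^{-c}\ln16)\ \ge\ 16^{c}+1 .
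\]
It follows that $16^{c_K}\ge K$, that is, $c_K\ge(\log K)/4$.
\end{proof}

\begin{theorem}\label{thm:rand}
Every randomized online algorithm for weighted flow time has competitive ratio
\[
\Omega(\log\Phi)=\Omega\bigl(\min\{\log\log W,\ \log\log\log P,\ \log\log\log D\}\bigr)
\]
against an oblivious adversary. In particular, none is $O(1)$-competitive.
\end{theorem}

\begin{proof}
The release dates in Section~\ref{sec:lower} depend only on the moves of the adversary. So the random adversary and Lemma~\ref{lem:stream} define a distribution over instances that does not depend on the algorithm. By Lemma~\ref{lem:randalg}, every deterministic algorithm has expected cost at least $\Lambda m^K/2$ on this distribution, and hence so does every randomized one. By Lemma~\ref{lem:randopt}, the expected optimum is at most $12\Lambda m^K/\log K$. Therefore some instance in the support has ratio at least $(\log K)/24$.

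Here $\log W$, $\log\log P$ and $\log\log D$ are all $O(K\log K)$. Given bounds on $W$, $P$ and $D$, we can thus choose $K$ with $\log K=\Omega(\log\Phi)$.
\end{proof}

\section{Conclusions and Open Problems}

We have shown that the best deterministic competitive ratio for weighted flow time on one machine is $\Theta(\min\{\log W,\log\log P,\log\log D\})$, and that randomization cannot reduce it to a constant.

The main question left is the exact randomized ratio, which lies between $\Omega(\log\Phi)$ and $O(\Phi)$. For the parking permit problem, randomization does give an exponential improvement~\cite{Meyerson}, and we conjecture that the same is true here. A second question is the dependence on $n$ alone. For unknown $f$ the deterministic ratio is $\Theta(\log n)$. For flow time, the stream of Lemma~\ref{lem:stream} is so long that our lower bound is only $\Omega(\log\log n)$. Finally, our results concern the costs \eqref{eq:cost}, and they do not bear on the integrality gap of the knapsack-cover relaxation for general $f_j$, which Cheung et al.~\cite{CMSV} place between 2 and~4.

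\end{document}
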